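\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amscd}

\title{Indecomposable higher Chow cycles on every Jacobian of genus at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{conv}{Conventions}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}
\addtocounter{section}{-1}

\begin{abstract}
For every smooth complex projective curve $C$ of genus $g\geq 3$, we show that $CH^g(J(C),1)_{\Q}$ contains uncountably many classes with trivial regulator which are distinct modulo decomposable cycles. The same holds for Prym varieties of dimension at least $3$ with irreducible theta divisor, and for all abelian varieties of dimension $3$, $4$ or $5$. For a generic curve of any genus $g\geq 3$ we obtain such classes in every codimension $k$ with $g/2+1<k\leq g$.
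\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the size of the group of indecomposable higher Chow cycles
\[
CH^k_{\ind}(X,1):=CH^k(X,1)_{\Q}\big/ \mathrm{Im}\big(CH^{k-1}(X)_{\Q}\otimes\C^*\big)
\]
when $X$ is a Jacobian or a related abelian variety. Our purpose is to remove both the genericity hypothesis and the bound on the genus from the known results.

Collino \cite{Co} found an indecomposable cycle $K\in CH^g(J(C),1)$ for $C$ generic hyperelliptic of genus $g$. Starting from $K$, Collino and Fakhruddin \cite{CF} proved for these curves that the Beauville components $CH^k_{\ind}(J(C),1)_s$ are uncountable when $3\leq s\leq k\leq g$. By specializing to the hyperelliptic locus, they also proved that $CH^g_{\ind}(J(C),1)$ is uncountable for a generic curve of genus $3\leq g\leq 12$. The bound on $g$ comes from a combinatorial hypothesis which they checked by computer. Finer invariants for products of cycles were later developed by Rosenschon and Saito \cite{RS} and by Kerr and Lewis \cite{KL}, who strengthened the result of \cite{CF} on Pontryagin products. We know of no earlier result covering all curves of a given genus $g\geq3$, or the generic curve of genus $g>12$.

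Our main result (Theorem \ref{thm:main} and Corollary \ref{cor:main}) is that $CH^g_{\ind}(J(C),1)_g$ is uncountable for \emph{every} curve of \emph{every} genus $g\geq 3$. This includes curves over number fields and Jacobians with complex multiplication. The conclusion also holds for every Prym variety of dimension $g\geq3$ with irreducible theta divisor, and hence for \emph{every} abelian variety of dimension $3$, $4$ or $5$.

The cycles come from a theta divisor $\Theta\subset A$. In Section \ref{sec:theta} we construct a correspondence $\alpha$ from $A$ to itself which preserves the holomorphic $g$-form and annihilates all points of $\Theta$. If $t$ is a torsion point, $\alpha$ also annihilates the points of $\Theta+t$. On $\Theta\cap(\Theta+t)$ it therefore vanishes for two reasons, and their difference is a family of higher cycles. If this family were countable modulo decomposable cycles, the relative cohomology $H^g(A,\Theta\cup(\Theta+t))$ would contain a Galois stable Hodge substructure of a particular shape. A period computation shows that no such substructure is stable under the monodromy obtained by moving $t$ in $A$. The two statements are linked by a Hilbert irreducibility theorem for torsion points (Theorem \ref{thm:hilbert}). Only $t$ is moved, so no genericity assumption on $A$ is needed.

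In the last section we return to the specialization method of \cite{CF}. A closed formula for a suitable cycle replaces their Hypothesis 4.1. For a generic curve of any genus $g\geq 3$ it shows that $CH^k_{\ind}(J(C),1)_s$ is nonzero for $g/2+1\leq s\leq k\leq g$, and uncountable if moreover $s>g/2+1$ (Theorem \ref{thm:generic}).

We do not settle the case of arbitrary abelian varieties of dimension at least $6$, where the only missing ingredient is the correspondence $\alpha$. Nor do we treat the components with $s<g$ for arbitrary curves, or with $s<g/2+1$ for generic ones.

\begin{conv}
Varieties are complex except in Section \ref{sec:hilbert}. Chow groups, motives and cohomology have rational coefficients. As in \cite{CF}, \emph{general} means outside a proper closed subset, and \emph{generic} means outside a countable union of such subsets. References to \cite{CF} follow the numbering of the arXiv version.

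Let $A$ be an abelian variety of dimension $g$. We write $*$ for the Pontryagin product, and $CH^k(A,m)_s$ for the subspace where $[n]_*$ acts by $n^{2g-2k+s}$ \cite{Be2,DM}. For $s\neq2$ the regulator vanishes on $CH^k(A,1)_s$, since its target is a quotient of $H^{2k-2}(A,\C)$. Let $I\subset CH_0(A)$ be the ideal of cycles of degree zero. The Albanese map identifies $I/I^{*2}$ with $A\otimes\Q$, and one has $I^{*g}=CH^g(A)_g$ and $I^{*(g+1)}=0$ \cite{Bl,Be2}.

We denote by $M(X)$ the covariant motive of $X$ in Voevodsky's category $DM_{gm}$ \cite{Vo}. Then $M(A)=\bigoplus_s M_s(A)$, where $M_s(A)=\mathrm{Sym}^sM_1(A)$ is the summand on which $[n]_*=n^s$ \cite{DM,Ku2}. For $S$ smooth,
\begin{equation}\label{eq:hom}
\begin{split}
\mathrm{Hom}(M(S)[m],M(A))&=CH^g(S\times A,m),\\
\mathrm{Hom}(M(S)(1)[2],M(A))&=CH^{g-1}(S\times A).
\end{split}
\end{equation}
\end{conv}

\section{Zero cycles on theta divisors}\label{sec:theta}

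In this section we isolate the property of a theta divisor which produces higher cycles, and verify it for Jacobians and Prym varieties. For Jacobians it is close to Collino's description of the Chow groups of symmetric products \cite{Co0}. The related question of the injectivity of $CH_0(\Theta)\to CH_0(A)$ is studied in \cite{BIL,Ba}; we do not use those results.

\subsection{Negligible divisors}
Let $A$ be an abelian variety of dimension $g$, and $\omega$ a nonzero holomorphic $g$-form on $A$.

\begin{defn}
A reduced divisor $\Theta\subset A$ is \emph{negligible} if there is a correspondence $\alpha\in CH^g(A\times A)$ such that $\alpha_*$ is the identity on $I^{*g}$ and $\alpha_*[a]=0$ for every point $a\in\Theta$.
\end{defn}

Translations act trivially on $I^{*g}$, so translates of a negligible divisor are negligible.

\begin{lem}\label{lem:alpha}
If $\Theta$ is negligible, there are a morphism $\alpha:M(A)\to M_g(A)\subset M(A)$ and a smooth dense open subset $\Theta^\circ\subset\Theta$ such that $\alpha^*\omega=\omega$ and $\alpha$ vanishes on $M(\Theta^\circ)$.
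\end{lem}

\begin{proof}
Compose the given correspondence with the projector onto $M_g(A)$. This preserves both conditions of the definition. By \cite{BS}, a correspondence which annihilates all points vanishes over a dense open subset of its source. In particular it acts as zero on holomorphic forms. The first fact gives $\Theta^\circ$.

For $J\subset\{1,\dots,g\}$ let $m_J:A^g\to A$ be the sum of the coordinates in $J$, and put $m=\sum_J(-1)^{g-|J|}m_J$. This correspondence sends $(y_1,\dots,y_g)$ to $([y_1]-[0])*\dots*([y_g]-[0])$. Hence $(\alpha-1)\circ m$ annihilates all points, and $m^*(\alpha^*\omega-\omega)=0$. But $m^*\omega$ is the K\"unneth component of $m_{\{1,\dots,g\}}^*\omega$ in $H^1(A,\C)^{\otimes g}$, which is nonzero. Thus $\alpha^*\omega=\omega$.
\end{proof}

\subsection{Newton's formula and Jacobians}
Call a map from a smooth projective variety to $CH_0(A)$ \emph{algebraic} if it is induced by a correspondence. Sums and Pontryagin products of algebraic maps are algebraic.

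Suppose that $A$ is an abelian subvariety of $J(B)$ for a curve $B$, and let $d:B\to I$ be algebraic. For $j\geq1$ the algebraic map $x\mapsto d(x)^{*j}$ extends to a homomorphism $p_j:Pic(B)\to CH_0(A)$. Composition with the class of a Poincar\'e bundle shows that $p_j$ is algebraic on each component of $Pic(B)$. Let $N_g$ be the polynomial expressing the $g$-th elementary symmetric function in terms of power sums, and set $e=N_g(p_1,\dots,p_g)$. On an effective divisor,
\begin{equation}\label{eq:newton}
e(x_1+\dots+x_r)=\sum_{i_1<\dots<i_g}d(x_{i_1})*\dots*d(x_{i_g}).
\end{equation}

\begin{lem}\label{lem:newton}
Assume that $p_1(y)$ has Albanese image $y$ in $A\otimes\Q$ for all $y\in A$. Then for any $L\in Pic(B)$ the algebraic map $y\mapsto e(L+y)$ on $A$ induces the identity on $I^{*g}$.
\end{lem}

\begin{proof}
The value on $([y_1]-[0])*\dots*([y_g]-[0])$ is the $g$-fold finite difference of $e(L+y)$ with steps $y_1,\dots,y_g$. The $p_j$ are additive, and $N_g$ is the sum of $p_1^g/g!$ and of monomials with fewer than $g$ factors. The finite difference is therefore $p_1(y_1)*\dots*p_1(y_g)$. Since $p_1(y_i)\equiv[y_i]-[0]$ modulo $I^{*2}$ and $I^{*(g+1)}=0$, the lemma follows.
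\end{proof}

\begin{prop}\label{prop:jac}
The theta divisor of any Jacobian is negligible.
\end{prop}

\begin{proof}
Take $A=J(B)$ and $d(x)=[x-x_0]-[0]$ for a base point $x_0$. By \eqref{eq:newton}, $e$ vanishes on effective divisors of degree $g-1$. Apply Lemma \ref{lem:newton} with $\deg L=g-1$.
\end{proof}

\subsection{Prym varieties}
Let $g\geq3$, and let $\mathcal P_g\subset\mathcal A_g$ be the closure of the locus of Prym varieties of connected \'etale double covers of curves of genus $g+1$. It is irreducible, it contains the Jacobians, and it equals $\mathcal A_g$ for $g\leq5$ \cite{Be1}.

\begin{prop}\label{prop:prym}
The theta divisor of every member of $\mathcal P_g$ is negligible.
\end{prop}

\begin{proof}
Negligibility passes from the geometric generic fibre of a one-parameter family to any special fibre. Indeed $\alpha$ specializes, compatibly with its action on zero cycles, and every point of the special abelian variety or theta divisor lifts after a finite base change. So we may assume that $A$ is the Prym variety of a generic cover $B\to C$. Let $\sigma$ be the covering involution. The primitive part of $H^g(A)$ is an irreducible Hodge structure, because this holds for a generic hyperelliptic Jacobian \cite[Proposition 1.2]{CF}.

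We recall Mumford's description \cite{Mu}. The line bundles on $B$ with norm $K_C$ form two translates $P^+$, $P^-$ of $A$, on which $h^0$ is even and odd respectively. Adding $\sigma x-x$ exchanges them. The theta divisor is the set of effective classes in $P^+$, while every class in $P^-$ is effective.

Put $u(x)=2(x-\sigma x)\in A$ and $d(x)=\frac18([u(x)]-[-u(x)])$. The Albanese image of $p_1(y)$ is $\frac12(y-\sigma y)=y$ for $y\in A$, so Lemma \ref{lem:newton} applies. It remains to show that $e$ vanishes on the effective classes of $P^+$.

Let $X$ be the quotient of $B^g$ by the group generated by the permutations and by the action of $\sigma$ on an even number of factors. It is an \'etale double cover of $C^{(g)}$. The anti-invariant part of its motive is
\[
M(X)^-\cong \mathrm{Sym}^g(M(B)^-)\cong M_g(A).
\]
As $d(\sigma x)=-d(x)$, the product $d(x_1)*\dots*d(x_g)$ descends to an anti-invariant algebraic map $d_X:X\to CH_0(A)$.

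If $N\in C^{(g)}$ has $h^0(N)=1$, there is a unique $N'\in C^{(g)}$ with $N+N'\in|K_C|$. Given a lift $D$ of $N$ to $B$, choose a lift $D'$ of $N'$ with $D+D'\in P^+$. The rule $D\mapsto D'$ defines a birational involution $\rho$ of $X$ commuting with the covering involution. Let $\varepsilon=\pm1$ be its eigenvalue on the line $H^{g,0}(X)^-$.

We claim that $\rho_*=\varepsilon$ on $CH_0(X)^-$. This is a standard application of finite dimensionality. By \cite{Ku1}, $M_g(A)=M^{\mathrm{prim}}\oplus M_{g-2}(A)(1)[2]$, and the second summand has no zero cycles. The endomorphism of $M^{\mathrm{prim}}$ induced by $\rho-\varepsilon$ kills $H^{g,0}$, so it is homologically trivial by irreducibility. A homologically trivial endomorphism of a summand of the motive of an abelian variety is nilpotent \cite{Ki}. Thus $\rho_*-\varepsilon$ is nilpotent on $CH_0(X)^-$. Since $\rho_*$ is an involution, the claim follows.

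Now let $x_1+\dots+x_{2g}$ be a lift of a general canonical divisor of $C$, with class in $P^{\pm}$. By the general position theorem, any $g$ of the points map to a divisor with $h^0=1$. For each partition into two divisors $D,D'$ of degree $g$, the claim gives $d_X(D')=\pm\varepsilon\, d_X(D)$. Hence the terms of \eqref{eq:newton} cancel in pairs on $P^{-\varepsilon}$. The map $B^{(2g)}\to C^{(2g)}$ is finite and flat, so the lifts of general canonical divisors are dense among the lifts of all canonical divisors. By specialization, $e$ vanishes on all effective classes of $P^{-\varepsilon}$.

If $\varepsilon=1$, then $e$ vanishes identically on $P^-$, contrary to Lemma \ref{lem:newton}. So $\varepsilon=-1$, which is what we needed.
\end{proof}

\section{Monodromy specializes to torsion points}\label{sec:hilbert}

Let $k$ be a finitely generated field of characteristic zero, $A$ an abelian variety over $k$, and $U\subset A$ a dense open subset. Put
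\[
\Pi_U=\ker\big(\pi_1(U)\to\pi_1(A)\big)\subset\pi_1(U_{\bar k}).
\]
By purity, $\Pi_U$ is topologically generated by the inertia groups above the prime divisors of $A_{\bar k}$ lying outside $U$. A closed point $t$ of $U$ has a decomposition group $G_t\subset\pi_1(U)$, defined up to conjugacy. Our aim is the following result.

\begin{thm}\label{thm:hilbert}
Let $\rho:\pi_1(U)\to GL_N(\Q_\ell)$ be continuous. Let $\fg$ be the Lie algebra of the Zariski closure of $\rho(\pi_1(U_{\bar k}))$, and let $\fp$ be the last term of the derived series of $\fg$. Then there is a torsion point $t\in U$ such that the Lie algebra of $\rho(G_t)$ contains $\fp$.
\end{thm}

\subsection{Finite covers}
Torsion points which do not lift to a given ramified cover were constructed by Zannier \cite{Za} and by Corvaja, Demeio, Javanpeykar, Lombardo and Zannier \cite[Lemma 6.3]{CDJLZ}. We need a variant for Galois groups. The idea of combining reduction modulo primes with the Galois action on torsion points comes from their work.

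We use Serre's theorem on homotheties \cite[Th\'eor\`eme 3]{Wi}: there is an integer $c\geq1$ such that, for every $u\in\widehat{\Z}^\times$, some element of $\mathrm{Gal}(\bar k/k)$ acts on the torsion of $A$ as $u^c$. It is stated for number fields, and follows for $k$ by specialization. In particular, a point $t$ of odd order is conjugate to $mt$ whenever $m$ is a power of $2^c$.

\begin{prop}\label{prop:finite}
Let $\rho$ be a continuous homomorphism from $\pi_1(U)$ to a finite group. There is a torsion point $t\in U$ with $\rho(G_t)\supset\rho(\Pi_U)$.
\end{prop}

\begin{proof}
Put $G=\rho(\Pi_U)$. We may replace $k$ by a finite extension and pull back by a multiplication map of $A$, since this does not change $\Pi_U$. Such covers are cofinal among the connected \'etale covers of $A$, so we may assume $\rho(\pi_1(U))=G$. Let $\mathcal C_1,\dots,\mathcal C_r$ be the conjugacy classes of $G$.

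We first choose powers $m_1,\dots,m_r$ of $2^c$ such that, with $U'=\bigcap_j[m_j]^{-1}U$, the map
\[
(\rho\circ[m_j]_*)_j:\Pi_{U'}\longrightarrow G^r
\]
is surjective. Suppose $m_1,\dots,m_{j-1}$ chosen. For a prime divisor $B$ outside $U$, the divisor $[m]^{-1}B$ is reduced of degree $m^2\deg B$. So for $m_j$ large, each $[m_j]^{-1}B$ has a component which meets $\bigcap_{i<j}[m_i]^{-1}U$. The inertia groups above these components map trivially to the first $j-1$ factors, and they generate the $j$-th factor. This completes the induction.

Spread everything out over a normal integral scheme $S$ of finite type over $\Z[1/2]$ with function field $k$. For each proper subgroup of $G^r$, the normalization of $A$ in the corresponding cover of $U'$ is geometrically integral, geometrically normal, and not \'etale over $A$. After shrinking $S$, these finitely many finite covers keep those properties on all fibres. Fix a closed point of $S$, with residue field $\F_q$ of characteristic $p$. On the fibre over it, $\Pi_{U'}$ still surjects onto $G^r$. The $G^r$-cover therefore stays geometrically connected after pull-back by any isogeny, in particular by $[N]$ with $N=\#A(\F_q)$.

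By the Chebotarev theorem over finite fields, for all large $n$ there is $x\in A(\F_{q^n})$ such that $y=Nx$ lies in $U'$ and, for every $j$, the Frobenius class of $m_jy\in U(\F_{q^n})$ is $\mathcal C_j$. Take for $n$ a large prime. The $q$-Frobenius acts on the $2$-primary and $p$-primary torsion through a profinite group whose order involves only finitely many primes. So it has the same fixed points there as its $n$-th power. Hence the order $e$ of $y$ is prime to $2p$.

Let $T$ be the connected component of the finite \'etale scheme $A[e]$ over $S[1/e]$ which contains $y$, and let $t$ be its generic point. By Serre's theorem $[m_j]$ maps $T$ to itself, so every $m_jy$ is a point of $T\cap U$. Since $T$ is normal, $\rho(G_t)$ is the image of $\pi_1(T\cap U)$. It therefore meets every conjugacy class of $G$, and so equals $G$.
\end{proof}

\subsection{Passage to $\ell$-adic representations}

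\begin{lem}\label{lem:lie}
Let $\mathfrak h$ be a finite dimensional Lie algebra over $\Q_\ell$, and $\fp=[\fp,\fp]$ an ideal with basis $x_1,\dots,x_d$. There are neighbourhoods of the $x_i$ such that any subalgebra $\mathfrak k$ meeting all of them contains $\fp$.
\end{lem}

\begin{proof}
Fix a norm and a linear complement $\mathfrak q$ of $\fp$, and write $x_i=\sum c_{ijl}[x_j,x_l]$. If the neighbourhoods are small, $\mathfrak k$ contains the graph of a linear map $u:\fp\to\mathfrak q$ of small norm. It then contains the elements
\[
\sum c_{ijl}\,[x_j+u(x_j),\,x_l+u(x_l)].
\]
Their components in $\fp$ are $x_i+O(\|u\|)$. As $\fp$ is an ideal, their components in $\mathfrak q$ are $O(\|u\|^2)$. So $\mathfrak k$ contains the graph of a map $u'$ with $\|u'\|\leq C\|u\|^2$, where $C$ is independent of $u$. Iterating, and using that $\mathfrak k$ is closed, we get $\fp\subset\mathfrak k$.
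\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hilbert}]
Consider the compact $\ell$-adic Lie groups
\[
H=\rho(\pi_1(U))\supset H'=\rho(\pi_1(U_{\bar k}))\supset H''=\rho(\Pi_U).
\]
The algebra $\fg$ is the algebraic hull of $\mathrm{Lie}\,H'$, so the two have the same derived algebra \cite[Corollary 7.9]{Bo}. Since $H'/H''$ is abelian, $\fp\subset\mathrm{Lie}\,H''$. Moreover $\fp$ is perfect and is normalized by $H$.

Choose a basis $x_i$ of $\fp$ so small that $\exp x_i\in H''$. Let $H_1\subset H$ be an open normal subgroup so small that $\log(\exp(x_i)H_1)$ lies in the neighbourhood of $x_i$ given by Lemma \ref{lem:lie}. Proposition \ref{prop:finite}, applied to $H/H_1$, gives a torsion point $t$ such that $\rho(G_t)$ meets every coset $\exp(x_i)H_1$. Now apply the lemma to $\mathrm{Lie}\,\rho(G_t)$.
\end{proof}

\section{The configuration of two theta divisors}\label{sec:config}

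Throughout this section $A$ is an abelian variety of dimension $g\geq3$, and $\Theta\subset A$ is an irreducible, symmetric, ample divisor. We first study the cohomology of $A$ relative to $\Theta\cup(\Theta+t)$ as $t$ varies. Then we construct the higher cycles and prove the main theorem.

For a mixed Hodge structure $H$ we write $H^{p,0}$ for the $(p,0)$ part of $Gr^W_pH$. This is an exact functor of $H$.

\subsection{A variation of mixed Hodge structure}
Let $\pi:\tilde A\to A$ be an embedded resolution of $\Theta$ which is an isomorphism outside $\mathrm{Sing}\,\Theta$, and let $\tilde\Theta$ be the strict transform. For $t\in A$ put
\[
A_t=\{(x,y)\in\tilde A\times\tilde A\ |\ \pi(x)-\pi(y)=t\},\qquad \pi_t(x,y)=\pi(x).
\]
Let $D_1,D_2\subset A_t$ be defined by $x\in\tilde\Theta$ and $y\in\tilde\Theta$ respectively, and set $D_t=D_1\cup D_2$ and $\Sigma_t=D_1\cap D_2$. Thus $\pi_t$ maps $D_1$ to $\Theta$ and $D_2$ to $\Theta+t$. By generic smoothness there is a dense open $U\subset A$ over which $A_t$, $D_1$, $D_2$, $\Sigma_t$ form smooth projective families, of dimensions $g$, $g-1$, $g-1$, $g-2$. We may also assume that $\pi_t$ is birational.

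The groups
\[
E_t=H^g(A_t,D_t)
\]
form an admissible variation of mixed Hodge structure $E$ on $U$, with weights $g-2$, $g-1$, $g$. Its lowest weight part $V=W_{g-2}E$ is the image of $H^{g-2}(\Sigma_t)$. The form $\pi_t^*\omega$ vanishes on $D_1$ and $D_2$, so it defines a relative class. These classes give a holomorphic section $[\omega]$ which generates the line bundle $F^gE$.

Let $\fg\subset\mathrm{End}(E_t)$ be the Lie algebra of the Zariski closure of the monodromy group, and $\fp$ the last term of its derived series. The invariants $V^{\fg}$ form the largest subvariation of $V$ with finite monodromy.

\subsection{The periods of $[\omega]$}
A class in $H_g(A_t,D_t)$ is represented by a chain $\Gamma$ with $\partial\Gamma=\gamma_1+\gamma_2$ and $\gamma_i$ supported on $D_i$. Then $\partial\gamma_2$ is a cycle on $\Sigma_t$. Up to sign, $\Gamma\mapsto\partial\gamma_2$ is dual to the map $H^{g-2}(\Sigma_t)\to E_t$. Below, $v$ and $v'$ denote invariant vector fields on $A$.

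\begin{lem}\label{lem:period}
For a flat family of classes $\Gamma$ one has
\begin{equation}\label{eq:period}
\partial_v\int_\Gamma\pi_t^*\omega=\int_{\gamma_2}\pi_t^*(\iota_v\omega).
\end{equation}
Moreover $\nabla_{v'}\nabla_v[\omega]$ is a section of $F^{g-2}V$.
\end{lem}

\begin{proof}
Trivialize the family $(A_t;D_1,D_2)$ differentiably over a ball $B\subset U$. The maps $\pi_t$ become a map $\Phi:A_{t_0}\times B\to A$. By the formulas of Cartan and Stokes, the left side of \eqref{eq:period} is the integral over $\partial\Gamma$ of the contraction of $\Phi^*\omega$ with the vector field $v$ on $B$. On $D_1\times B$ the map $\Phi$ factors through $\tilde\Theta$, where $\omega$ vanishes. On $D_2\times B$ we have $\Phi=\Psi+t$, with $\Psi$ factoring through $\tilde\Theta$. So only the derivative of the term $t$ contributes, and this gives \eqref{eq:period}.

Suppose $\Gamma$ is orthogonal to $V$. Then $\partial\gamma_2$ bounds in $\Sigma_t$, and we can choose $\gamma_2$ to be a cycle. The right side of \eqref{eq:period} is now a period of a fixed closed form on $A$, so it is locally constant. Hence $\nabla_{v'}\nabla_v[\omega]$ lies in $V$. It lies in $F^{g-2}$ by Griffiths transversality.
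\end{proof}

\begin{lem}\label{lem:lens}
For general $v$, the section $\nabla_v^2[\omega]$ is not a section of $V^{\fg}$.
\end{lem}

\begin{proof}
The Gauss map of an irreducible ample divisor is dominant \cite[Proposition 4.4.2]{BL}. Let $a$ be a smooth point of $\Theta$ where it is \'etale. A general $v$ is transverse to $\Theta$ at $a$, and $t=2a+\epsilon v$ lies in $U$ for all small $\epsilon>0$.

Take linear coordinates $(z,w)\in\C^{g-1}\times\C$ centred at $a$, with $v=\partial/\partial w$ and $T_a\Theta=\{w=0\}$. Near $a$, $\Theta$ is the graph $w=q(z)$ of a function with a nondegenerate critical point at $0$. By symmetry $\Theta+t=t-\Theta$, which is the graph $w=\epsilon-q(-z)$. The map $\pi_t$ is an isomorphism over a fixed ball around $a$. Choose Morse coordinates $\zeta$ with $q(z)+q(-z)=\sum\zeta_i^2$. For a fixed small $r$, the variety $\Sigma_t$ contains the connected open set
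\[
Q_\epsilon=\Big\{\zeta\in\C^{g-1}\ \Big|\ \sum\zeta_i^2=\epsilon,\ |\zeta|<r\Big\}.
\]

Lift the real ball $b_\epsilon=\{\zeta\in\mathbb R^{g-1}\,|\,\sum\zeta_i^2\leq\epsilon\}$ to the two graphs, with opposite orientations. We get chains $\gamma_1,\gamma_2$ whose sum bounds a chain $\Gamma_\epsilon$ near $a$. The cycle $\delta_\epsilon=\partial\gamma_2$ is the vanishing sphere in $Q_\epsilon$. By \eqref{eq:period},
\[
\frac{d}{d\epsilon}\int_{\Gamma_\epsilon}\omega=\int_{b_\epsilon}h(\zeta)\,d\zeta_1\cdots d\zeta_{g-1}
\]
with $h$ holomorphic and $h(0)\neq0$. This is asymptotic to a nonzero multiple of $\epsilon^{(g-1)/2}$, so it is not constant. Thus $\nabla_v^2[\omega]$ pairs nontrivially with $\Gamma_\epsilon$ for some small $\epsilon$.

Suppose that $\nabla_v^2[\omega]$ lies in $V^{\fg}$. By semisimplicity, its value at this $\epsilon$ is the image of a holomorphic $(g-2)$-form on $\Sigma_t$ whose class has a finite monodromy orbit. The Hodge decomposition of a polarized variation with finite monodromy is flat. Transporting the class, we obtain holomorphic forms $\eta_\epsilon$ for all small $\epsilon>0$. Their $L^2$ norm and their period $\kappa=\int_{\delta_\epsilon}\eta_\epsilon\neq0$ are independent of $\epsilon$.

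Average $\eta_\epsilon|_{Q_\epsilon}$ under $SO(g-1,\mathbb R)$. This preserves the period and does not increase the norm. An invariant holomorphic function on $Q_\epsilon$ is constant, since it is constant on the maximal totally real submanifold $\delta_\epsilon$. So the average is a scalar multiple of the residue form $\nu_\epsilon=d\zeta_1\cdots d\zeta_{g-1}/d(\sum\zeta_i^2)$. It follows that
\[
|\kappa|\leq C\,\frac{|\int_{\delta_\epsilon}\nu_\epsilon|}{\|\nu_\epsilon\|_{L^2(Q_\epsilon)}}
=C'\,\frac{\epsilon^{(g-3)/2}}{\|\nu_\epsilon\|_{L^2(Q_\epsilon)}}.
\]
As $\epsilon\to0$, the lower limit of the denominator is at least the norm of $\nu_0$ on the smooth part of the cone $Q_0$. That norm is positive. It is infinite when $g=3$, since $\nu_0$ then has logarithmic poles. So $\kappa=0$, a contradiction.
\end{proof}

\begin{prop}\label{prop:hodge}
Let $t\in U$, and let $E'\subset E_t$ be a mixed Hodge substructure stable under $\fp$. If $E'^{\,g,0}\neq0$, then $E'^{\,g-2,0}\neq0$.
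\end{prop}

\begin{proof}
Pass to a finite \'etale cover of $U$ on which the Zariski closure of the monodromy group is connected. The image of $\fg$ in $\mathrm{End}(Gr^WE_t)$ is semisimple \cite[4.2.9]{De}, so $\fp$ has the same image.

If $L$ is a quotient variation of $E$, then $L^{\fp}$ is its largest subsystem with unipotent monodromy. Indeed, $\fp$ is perfect, so it acts trivially on any unipotent subsystem. Conversely $L^{\fp}$ is stable under $\fg$, and $\fg$ acts trivially on its weight graded pieces. By the theorem of the fixed part \cite{SZ}, the monodromy invariants of an admissible variation form a subvariation. Applying this repeatedly, we see that $L^{\fp}$ is a subvariation of mixed Hodge structure.

Suppose $E'^{\,g,0}\neq0$ and $E'^{\,g-2,0}=0$. The Hodge substructure $V'=E'\cap V_t$ is stable under $\fp$, hence under $\fg$. It extends to a subvariation $V'$ of $V$, by the theorem of the fixed part applied to the orthogonal projector onto it. We have $F^{g-2}V'=0$. Put
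\[
L=E/(V'+V^{\fg}),\qquad \overline V=V/(V'+V^{\fg})\subset L.
\]
By semisimplicity, $\overline V{}^{\fp}=0$.

By Lemma \ref{lem:period}, the $\nabla_v[\omega]$ give global flat sections of $E/V$. Modulo their span, $[\omega]$ is also a global flat section. So the image of $[\omega]$ lies in a unipotent subsystem of $E/V$, that is, $\fp[\omega]_t\subset V_{t}\otimes\C$. Since $[\omega]_t\in E'\otimes\C$, we get $\fp[\omega]_t\subset V'\otimes\C$.

Thus $F^gL^{\fp}$ is nonzero at $t$. Hodge numbers are constant in a variation, so the whole section $[\omega]$ lies in $L^{\fp}$. Then $\nabla_v^2[\omega]$ maps into $L^{\fp}\cap\overline V=0$. It is therefore a section of $F^{g-2}(V'+V^{\fg})=F^{g-2}V^{\fg}$, contrary to Lemma \ref{lem:lens}.
\end{proof}

\subsection{Construction of the cycles}
Assume from now on that $\Theta$ is negligible, and fix $\alpha$ and $\Theta^\circ$ as in Lemma \ref{lem:alpha}. Remove from $D_t$ the points $(x,y)$ for which $x$ or $y$ lies in $\tilde\Theta\setminus\pi^{-1}(\Theta^\circ)$. This leaves open subsets $D^\circ\subset D_t$, $D_i^\circ\subset D_i$ and $\Sigma^\circ\subset\Sigma_t$. By a dimension count, after shrinking $U$ they are dense for all $t\in U$. We represent $M(D^\circ)$ by the complex of smooth varieties $\Sigma^\circ\to D_1^\circ\sqcup D_2^\circ$, so there is a distinguished triangle
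\[
M(\Sigma^\circ)\longrightarrow M(D_1^\circ)\oplus M(D_2^\circ)\longrightarrow M(D^\circ)\stackrel{\partial}{\longrightarrow}M(\Sigma^\circ)[1].
\]
Let $j:M(D^\circ)\to M(A_t)$ be the natural map.

Let $t\in U$ be a torsion point, of order $n$. Translation by $t$ is the identity on $M(A)$, since its composite with $[n]$ is $[n]$, and $[n]_*$ is invertible. So $\alpha$ vanishes on both $M(\Theta^\circ)$ and $M(\Theta^\circ+t)$. Hence $\alpha\circ\pi_t\circ j$ vanishes on both $M(D_i^\circ)$, and we can write
\begin{equation}\label{eq:xi}
\alpha\circ\pi_t\circ j=\xi\circ\partial,\qquad \xi:M(\Sigma^\circ)[1]\longrightarrow M_g(A).
\end{equation}
Fix any such $\xi$. By \eqref{eq:hom} it is an element of $CH^g(\Sigma^\circ\times A,1)$. Its restrictions form a family of higher cycles
\[
\xi_x\in CH^g(A,1)_g,\qquad x\in\Sigma^\circ.
\]

\subsection{Indecomposability}
We use Huber's realization \cite{Hu}. It attaches cohomology groups to an object of $DM_{gm}$ over a finitely generated field $k\subset\C$. They carry a mixed Hodge structure and, after tensoring with $\Q_\ell$, an action of $\mathrm{Gal}(\bar k/k)$. These structures are functorial, are compatible with long exact sequences, and are the usual ones on complexes of smooth varieties. Any finite diagram in $DM_{gm}(\C)$ is defined over some such field.

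That decomposable cycles contribute only Tate twists after spreading out is the principle behind the criterion of Lewis \cite{Le} and its refinements in \cite{RS,KL}. We use it here as well.

\begin{thm}\label{thm:main}
Let $A$ be an abelian variety of dimension $g\geq3$ containing an irreducible, symmetric, ample divisor which is negligible. Then, for a suitable torsion point $t$, the classes $\xi_x$ form an uncountable subset of $CH^g_{\ind}(A,1)_g$.
\end{thm}

\begin{proof}
Choose a finitely generated field $k$ over which $A$, $\Theta$, $\pi$ and $U$ are defined. Then $E\otimes\Q_\ell$ comes from a lisse sheaf on $U$ over $k$. Let $t$ be given by Theorem \ref{thm:hilbert}. Every subspace of $E_t\otimes\Q_\ell$ which is stable under an open subgroup of $\mathrm{Gal}(\bar k/k(t))$ is then stable under $\fp$. Assuming that the classes $\xi_x$ form a countable set, we shall contradict Proposition \ref{prop:hodge}.

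Let $k_0\subset\C$ be a countable algebraically closed field over which $\xi$ and representatives of all these classes are defined. Let $S$ be a component of $\Sigma^\circ$, and $x\in S$ a point which is generic over $k_0$. Then
\[
\xi_x=c+\sum_{i=1}^r Z_i\otimes\lambda_i
\]
with $c\in CH^g(A,1)$ defined over $k_0$, $Z_i\in CH^{g-1}(A)$ and $\lambda_i\in\C^*$. Spread this identity out over a $k_0$-variety dominating $S$, and restrict to a multisection. After shrinking $S$ we obtain a finite \'etale cover $S'\to S$ with
\[
\xi|_{S'}=c+\sum_{i=1}^r\mathcal Z_i\cdot f_i,\qquad \mathcal Z_i\in CH^{g-1}(S'\times A),\quad f_i\in\mathcal O(S')^*.
\]
A unit on $S'$ defines a morphism $M(S')[1]\to M(S')(1)[2]$. By \eqref{eq:hom}, $\xi|_{S'}$ therefore factors through $\Q[1]\oplus M(S')(1)[2]^{\oplus r}$. So does $\xi|_S$, since the transfer splits $M(S')\to M(S)$.

Do this for each component, and remove from $D^\circ$ the closed subset of $\Sigma^\circ$ which has been discarded. Equation \eqref{eq:xi} remains valid. We obtain a morphism of distinguished triangles
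\[
\begin{CD}
M(D^\circ) @>j>> M(A_t) @>>> M(A_t,D^\circ)\\
@VVV @VV{\alpha\circ\pi_t}V @VV{\phi}V\\
N @>>> M(A) @>>> R
\end{CD}
\]
in which $N$ is a sum of motives of the form $\Q[1]$ and $M(S')(1)[2]$, and $R$ is the cone of $N\to M(A)$.

Since $g\geq3$, the motive $\Q[1]$ has no cohomology in degrees $g-1$ and $g$. The cohomology of the other summands of $N$ has only Hodge types $(p,q)$ with $p,q\geq1$. Hence $H^g(R)^{p,0}=H^g(A)^{p,0}$ for all $p$. Let $H\subset H^g(A_t,D^\circ)$ be the image of $\phi^*$. Then $H^{g-2,0}=0$. Also $H^{g,0}\neq0$, because $\pi_t^*\alpha^*\omega=\pi_t^*\omega\neq0$.

Restriction from a smooth variety to a dense open subset is an isomorphism on $(p,0)$ parts in all degrees, since the cohomology with supports in the complement has only types with $p,q\geq1$. Apply this to $D_1$, $D_2$ and $\Sigma_t$. By the five lemma, the restriction
\[
E_t=H^g(A_t,D_t)\longrightarrow H^g(A_t,D^\circ)
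\]
is an isomorphism on all $(p,0)$ parts. So the inverse image $E'\subset E_t$ of $H$ is a mixed Hodge substructure with $E'^{\,g,0}\neq0$ and $E'^{\,g-2,0}=0$.

The whole construction is defined over a finitely generated extension of $k(t)$. Therefore $E'\otimes\Q_\ell$ is stable under an open subgroup of $\mathrm{Gal}(\bar k/k(t))$, and $E'$ is stable under $\fp$. This contradicts Proposition \ref{prop:hodge}.
\end{proof}

\begin{cor}\label{cor:main}
Let $A$ be an abelian variety of dimension $g\geq3$. The group $CH^g_{\ind}(A,1)_g$ is uncountable in each of the following cases:
\begin{enumerate}
\item $A$ is isogenous to the Jacobian of a smooth projective curve;
\item $A$ is isogenous to a member of $\mathcal P_g$ with irreducible theta divisor;
\item $g=3$, $4$ or $5$.
\end{enumerate}
\end{cor}

\begin{proof}
The group depends only on the isogeny class of $A$. The first two cases follow from the theorem and Propositions \ref{prop:jac} and \ref{prop:prym}. The orbits of $Sp_{2g}(\Q)$ in Siegel space are dense, so every abelian variety of dimension $g\geq 2$ is isogenous to a principally polarized one with irreducible theta divisor. As $\mathcal P_g=\mathcal A_g$ for $g\leq5$, the third case follows from the second.
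\end{proof}

\begin{rem}
Let $f:X\to A$ be a surjective morphism from a smooth projective variety, with $A$ as in the corollary. Then $CH^k_{\ind}(X,1)$ is uncountable for $g\leq k\leq\dim X$. Indeed, for $h$ ample, the map $\zeta\mapsto h^{k-g}f^*\zeta$ has a multiple of $\eta\mapsto f_*(h^{\dim X-k}\eta)$ as a left inverse, and both maps preserve decomposable cycles. This applies to $X=C^n$ for every curve $C$ of genus $g\geq3$ and every $n\geq g$.
\end{rem}

\section{Lower codimension for generic curves}\label{sec:generic}

We now follow the plan of \cite[Section 4]{CF}: attach a cycle to a divisor of order two, and specialize to a hyperelliptic curve. The new ingredient is a choice of cycle whose specialization can be computed in every degree.

We first state what we use from \cite{CF}. Let $C_0$ be a generic hyperelliptic curve of genus $g\geq3$, with distinct Weierstrass points $w_1,w_2$ and a function $f_0$ with divisor $2w_1-2w_2$. Embed $C_0$ in its Jacobian by means of $w_1$. Collino's cycle $K$ is the sum of the chain $C_0\otimes f_0$ and its translate by $w_1-w_2$. Let $\lambda(t)$ be the component of $[t-w_1]$ in $CH^g(J(C_0))_1$.
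\begin{enumerate}
\item[(a)] The class of $K$ lies in $CH^g_{\ind}(J(C_0),1)_2$ \cite[Lemma 1.6]{CF}.
\item[(b)] For $m\leq g-2$ and generic $(t_1,\dots,t_m)\in C_0^m$, the class $K*\lambda(t_1)*\dots*\lambda(t_m)$ is indecomposable. For $m=g-2$ this is \cite[Theorem 1.2]{CF}, as the components with $s>g$ vanish \cite[Proposition 1.4]{CF}. The case of smaller $m$ follows.
\item[(c)] Let $\mathcal X$ be a smooth projective family over a smooth curve. An element of $CH^k(\mathcal X,1)$ which is decomposable on generic fibres is decomposable on every fibre \cite[Theorem 2.1]{CF}.
\end{enumerate}

\subsection{A cycle from the logarithmic mean}
Take indeterminates $X$, $A_1,\dots,A_n$ and $B_1,\dots,B_n$, and put
\[
F=\prod_i(X-A_i),\qquad G=\prod_i(X-B_i),\qquad L=\log(F/G)\in X^{-1}\Q[A,B][[X^{-1}]].
\]
Define a homogeneous polynomial $P$ of degree $n+1$ by requiring that $P$ vanish at $X=0$, and that $P'=\partial P/\partial X$ be the polynomial part of
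\[
\frac{F-G}{\log F-\log G}=G\sum_{j\geq0}\frac{L^j}{(j+1)!}.
\]

\begin{lem}\label{lem:poly}
$\sum_i P(A_i)=\sum_iP(B_i)$.
\end{lem}

\begin{proof}
The difference is the coefficient of $X^{-1}$ in $PL'$, hence in $-P'L$. By construction $P'L=F-G+O(X^{-2})$, so this coefficient is zero.
\end{proof}

Let $\mathcal M$ be a connected moduli space of curves of genus $g$ with level $4$ structure, and $\epsilon$ a section of order two of the universal Jacobian. Let $\mathcal F$ be the space of tuples
\[
y=(C;a_1,\dots,a_n;b_1,\dots,b_n)\quad\text{with}\quad C\in\mathcal M,\quad \sum_i(a_i-b_i)=\epsilon\ \text{ in } J(C).
\]
The points are allowed to coincide, so $\mathcal F$ is proper over $\mathcal M$. Choose $f$ on $C$ with divisor $2\sum(a_i-b_i)$. To a monomial $X^jA^\mu B^\nu$ of $P$ attach the push-forward of the chain $C\otimes f$ under
\[
C\longrightarrow J(C),\qquad x\longmapsto2\Big(jx+\sum\mu_ia_i+\sum\nu_ib_i-(n+1)a_1\Big).
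\]
Let $Z_y$ be the sum of these chains, weighted by the coefficients of $P$. Its boundary is the image of $2\sum_i(P(A_i)-P(B_i))$ in the group ring of $J(C)$ under
\begin{equation}\label{eq:subst}
A_i\longmapsto[2(a_i-a_1)],\qquad B_i\longmapsto[2(b_i-a_1)].
\end{equation}
So $Z_y$ is a higher cycle, by Lemma \ref{lem:poly}. Let $\zeta_y$ be its component in $CH^g_{\ind}(J(C),1)_{n+1}$. It does not depend on the choice of $f$.

\begin{lem}\label{lem:special}
At $y=(C_0;w_1,t_2,\dots,t_n;w_2,t_2,\dots,t_n)$, with $\epsilon=w_1-w_2$, one has
\[
\zeta_y=(-1)^{n-1}2^n\,K*\lambda(t_2)*\dots*\lambda(t_n).
\]
\end{lem}

\begin{proof}
Under \eqref{eq:subst}, $A_1$ and $B_1$ go to $1$, while $A_i$ and $B_i$ go to $T_i=[2(t_i-w_1)]$ for $i\geq2$. So $L$ becomes zero, and $P$ becomes a polynomial $\sum P_jX^j$ with derivative $(X-1)\prod_{i\geq2}(X-T_i)$. The chain attached to $X^j$ is $[2j]_*(C_0\otimes f_0)=\frac12[2j]_*K$. By (a) it equals $\frac12j^2[2]_*K$ modulo decomposable cycles. Now
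\[
\sum_jj^2P_j=P''(1)+P'(1)=\prod_{i\geq2}(1-T_i).
\]
Hence $Z_y=\frac12[2]_*\big(K*([0]-[t_2-w_1])*\dots*([0]-[t_n-w_1])\big)$ in $CH^g_{\ind}(J(C_0),1)$. Take the component with $s=n+1$.
\end{proof}

\subsection{Deformation to a generic curve}

\begin{lem}\label{lem:closed}
The loci $\{\zeta_y=0\}\subset\mathcal F$ and $\{\zeta_y=\zeta_{y'}\}\subset\mathcal F\times_{\mathcal M}\mathcal F$ are unions of closed subvarieties defined over $\overline{\Q}$.
\end{lem}

\begin{proof}
The first locus is stable under $\mathrm{Aut}(\C/\overline{\Q})$. If it contains $y$, it thus contains all generic points of the smallest subvariety $Y$ over $\overline{\Q}$ through $y$. Join $y$ to any given point of $Y$ by a smooth curve mapping to $Y$. Locally on this curve, $f$ can be chosen as a rational function on the total space of the family of curves, with divisor $2\sum(a_i-b_i)$. Our construction then gives a higher cycle on the family of Jacobians which restricts to the cycles $Z_y$, and (c) applies. The second locus is treated in the same way.
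\end{proof}

Assume $g/2\leq n\leq g-1$. Let $y_0$ be a point as in Lemma \ref{lem:special} with $(t_2,\dots,t_n)$ generic, and let $Y$ be an irreducible component of $\mathcal F$ through $y_0$.

\begin{lem}\label{lem:deform}
The map $Y\to\mathcal M$ is dominant, of relative dimension $2n-g$. Near $y_0$, every point of $\mathcal F$ above $C_0$ has $a_1=w_1$, $b_1=w_2$, and $a_i=b_i$ for $i\geq2$.
\end{lem}

\begin{proof}
Since $\mathcal F$ is locally cut out by $g$ equations, $\dim Y\geq2g+2n-3$. If $a_i=b_i$ for all $i\geq2$, then $C$ is hyperelliptic and $a_1,b_1$ are Weierstrass points. This locus has dimension $2g+n-2$. If one of these $n-1$ equations held on all of $Y$, imposing the other $n-2$ would leave dimension at least $2g+n-1$, which is impossible. So the $2n$ points are distinct at a general point of $Y$.

We have $h^0(K_{C_0}-w_1-w_2)=g-2\leq2(n-1)$, and the $t_i$ are general, so $h^0(K_{C_0}-w_1-w_2-2\sum t_i)=0$. By semicontinuity, $h^0(K_C-\sum a_i-\sum b_i)=0$ at a general point of $Y$. The difference map $C^{2n}\to J(C)$ is therefore smooth there, which proves the first assertion.

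Let $\sigma$ be the hyperelliptic involution. Above $C_0$, the divisor $\sum a_i+\sum\sigma b_i$ lies in $|w_1+w_2+(n-1)g^1_2|$. As $n+1\leq g$, this system is $w_1+w_2+|(n-1)g^1_2|$, and its moving part consists of sums of conjugate pairs. The points $w_1,w_2,t_i,\sigma t_i$ are distinct, so the second assertion follows.
\end{proof}

\begin{thm}\label{thm:generic}
Let $C$ be a generic curve of genus $g\geq3$. Then $CH^k_{\ind}(J(C),1)_s$ is nonzero for $g/2+1\leq s\leq k\leq g$, and uncountable for $g/2+1<s\leq k\leq g$.
\end{thm}

\begin{proof}
Put $n=s-1$, and take first $k=g$. By Lemma \ref{lem:special} and (b), $\zeta_{y_0}\neq0$. By Lemma \ref{lem:closed}, $\zeta_y\neq0$ for generic $y\in Y$. Since $Y$ dominates $\mathcal M$, the group is nonzero.

Now let $2n>g$, and suppose the group is countable for one curve which is generic over $\overline{\Q}$. By conjugation it is countable for all such curves. By Lemma \ref{lem:closed}, $\zeta$ is then constant on each irreducible component of a generic fibre of $Y\to\mathcal M$. Let $R$ be the irreducible component of $Y\times_{\mathcal M}Y$ containing the diagonal. Near a general point of the diagonal, $R$ consists of pairs lying on the same irreducible component of a fibre. Hence, by Lemma \ref{lem:closed} again, $\zeta_y=\zeta_{y'}$ on all of $R$.

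Every component of a fibre of the first projection $R\to Y$ has dimension at least $2n-g>0$. So there is a complete irreducible curve through $y_0$, lying above $C_0$, on which $\zeta$ is constant. By Lemma \ref{lem:deform}, all its points have the form considered in Lemma \ref{lem:special}. Some coordinate $t_i$ is nonconstant on this curve, so it takes the value $w_1$. At that point $\zeta$ vanishes, because $\lambda(w_1)=0$. This contradicts $\zeta_{y_0}\neq0$.

The passage to $k<g$ is that of \cite{CF}. By K\"unnemann's hard Lefschetz theorem \cite{Ku1}, multiplication by $\Theta^{g-s}$ is an isomorphism
\[
CH^s_{\ind}(J(C),1)_s\longrightarrow CH^g_{\ind}(J(C),1)_s,
\]
and it factors through $CH^k_{\ind}(J(C),1)_s$ for $s\leq k\leq g$.
\end{proof}

\end{document}
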